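# A uniform power saving for the thin part of congruence locally symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a symmetric space of noncompact type. We prove that there are $\alpha,\beta>0$ such that, in every irreducible congruence quotient of $X$ of volume $V$, the points of injectivity radius at most $\beta\log V$ have volume at most $V^{1-\alpha}$. The number field, the commensurability class and the level are arbitrary, and torsion and cusps are allowed. This proves a conjecture of Frączyk, Hurtado and Raimbault. We deduce uniform power savings for Betti numbers, for multiplicities of non-tempered representations, and for the genus of Shimura curves.

## 1. Introduction

Let $G$ be a connected centre-free semisimple Lie group without compact factors. Let $X$ be its symmetric space, with a fixed invariant metric. For a lattice $\Gamma\subset G$ put $M=\Gamma\backslash X$, $V=\operatorname{vol}M$, and
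$$\Gamma(x,r)=\{\gamma\in\Gamma:\operatorname{dist}(x,\gamma x)\le r\},\qquad M_{\le r}=\Gamma\backslash\{x\in X:\Gamma(x,r)\ne\{1\}\}.$$
A sequence of such quotients *Benjamini–Schramm converges* to $X$ if $\operatorname{vol}(M_{\le r})/V\to0$ for every $r$. For congruence lattices the following much stronger statement was expected.

**Conjecture** ([FHR2, Conjecture 1.1]). *There are $\alpha,\beta>0$, depending only on $G$, such that $\operatorname{vol}(M_{\le\beta\log V})\le V^{1-\alpha}$ for every irreducible congruence lattice $\Gamma\subset G$.*

### Previous results

Write $d$ for the degree of the trace field of an irreducible arithmetic lattice.

* Abért, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet proved a power saving for the congruence subgroups of one fixed cocompact lattice, with constants depending on that lattice [7s, Theorem 1.12]. See also Finis and Lapid [FL].
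* For torsion-free congruence lattices in $\mathrm{PGL}_2(\mathbb R)$ and $\mathrm{PGL}_2(\mathbb C)$, Frączyk [F] proved $\operatorname{vol}(M_{\le r})\ll V^{11/12}$ for $r\le\eta d+O(1)$. Frączyk and Raimbault [FR] allowed torsion, but obtained no rate.
* For general $G$, Frączyk, Hurtado and Raimbault proved $\operatorname{vol}(M_{\le\eta d})\le e^{-cd}V$ [FHR1, Theorem D]. In [FHR2] they proved Benjamini–Schramm convergence for all congruence lattices, with no rate when $d$ is bounded.
* For arbitrary lattices in simple groups of higher rank, Gekhtman, Machado, Solan and Yifrach [GMSY] proved $\operatorname{vol}(M_{\le r})\ll V(\log^*V)^{-1/8}$ for fixed $r$. Here $\log^*$ is the iterated logarithm.

### New results

**Theorem A.** *There are $\alpha,C>0$, depending only on $G$, such that for every irreducible congruence lattice $\Gamma\subset G$ and every $r\ge0$,*
$$\operatorname{vol}(M_{\le r})\le C\,e^{\,r-\alpha d}\,V^{1-\alpha}.$$
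*Consequently the Conjecture holds.*

Radii of order $\log V$ are the largest possible, because balls in $X$ grow exponentially. We do not compute $\alpha$.

Put $\ell=\operatorname{rk}_{\mathbb C}G-\operatorname{rk}_{\mathbb C}K_\infty$, where $K_\infty\subset G$ is maximal compact. Let $\beta_i^{(2)}(X)$ be the $L^2$-Betti numbers of $X$ per unit volume.

**Corollary B.** *Let $\Gamma\subset G$ be a cocompact irreducible congruence lattice with $V\ge2$. The following hold with constants $c,C>0$ independent of $\Gamma$.*

1. *If $\ell=0$, or if $|2i-\dim X|>\ell$, then $|b_i(M)-\beta_i^{(2)}(X)V|\le CV^{1-c}$.*
2. *If $\ell>0$, then $b_i(M)\le CV/(\log V)^{\ell}$ for all $i$.*
3. *A non-tempered irreducible unitary representation $\xi$ has multiplicity at most $C_\xi V^{1-c_\xi}$ in $L^2(\Gamma\backslash G)$.*

The previous uniform error term for Betti numbers was $O(V/d)$ [FHR2, Theorem C]. Part 2 gives $b_1\ll V/\log V$ for all closed congruence hyperbolic 3-orbifolds. The next result makes the genus theorem of [FR] quantitative.

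**Corollary C.** *For every congruence lattice $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$, the genus of $\Gamma\backslash\mathbb H^2$ is $V/4\pi+O(V^{1-\alpha})$, with absolute constants.*

**Corollary D.** *If $G$ has real rank at least two, then $\operatorname{vol}(M_{\le r})\le Ce^rV^{1-\alpha}$ for every non-uniform irreducible lattice in $G$.*

### The method

Let $W_R\subset M$ be the image of the set of $x$ for which $\Gamma(x,R)$ generates a Zariski dense subgroup of the algebraic group defining $\Gamma$. Theorem A follows from three estimates:
$$\operatorname{vol}(M_{\le r})\le\operatorname{vol}(W_R)+Ce^{-c(R-r)}V\qquad(0\le r\le R),\tag{I}$$
$$\operatorname{vol}(W_R)\le e^{C(R+d)}V^{1-\sigma},\tag{II}$$
$$W_R=\emptyset\quad\text{for }R\le\varepsilon d.\tag{III}$$
Estimate (III) is a form of the arithmetic Margulis lemma of [FHR1]. The other two are new.

Estimate (I) is a quantitative form of the Borel density theorem for invariant random subgroups [7s], whose proof goes back to Furstenberg [Fu]. The idea of using such a theorem to discard troublesome elements comes from [FR] and [FHR2], where it is the step that loses the rate.

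Estimate (I) lets us count conjugacy classes of Zariski dense *tuples* instead of single elements. These have trivial centralisers, so the proof of (II) needs no orbital integrals, volumes of centralisers or character bounds.

## 2. Conventions

The letters $C$ and $c$ denote positive constants that depend only on $G$ and may change from line to line. "Bounded" means bounded in terms of $G$.

An irreducible arithmetic lattice $\Gamma\subset G$ comes with a number field $k$ of degree $d$, an absolutely simple adjoint $k$-group $\mathbf H$, and an identification $G=\prod_{v\in S}\mathbf H(k_v)^\circ$. Here $S$ is the set of archimedean places at which $\mathbf H$ is noncompact. Since $\mathbf H$ is adjoint, $\Gamma$ is an arithmetic subgroup of $\mathbf H(k)$ [BP, Proposition 1.2]. Put $H_+=\mathbf H(k)\cap G$.

Let $\mathfrak h=\operatorname{Lie}\mathbf H$, $n=\dim\mathfrak h$, $E=\operatorname{End}_k(\mathfrak h)$ and $N=n^2$. We view $\mathbf H\subset\mathrm{SL}(\mathfrak h)$ as the identity component of $\operatorname{Aut}(\mathfrak h)$. The numbers $n$, $|S|$ and $[\operatorname{Aut}(\mathfrak h)(k):H_+]$ are bounded.

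Let $\pi:\widetilde{\mathbf H}\to\mathbf H$ be the simply connected cover, with kernel $\mathbf Z$. The groups $\widetilde{\mathbf H}(k_v)$ are connected for archimedean $v$, so $\pi(\widetilde{\mathbf H}(k))\subset H_+$. We call $\Gamma$ a **congruence lattice** if it contains $\pi(\widetilde{\mathbf H}(k)\cap U)$ for some compact open subgroup $U\subset\widetilde{\mathbf H}(\mathbb A_f)$. This includes the lattices defined by congruence conditions in $\mathbf H$, and all maximal arithmetic lattices.

Let $\mathcal O$ be the ring of integers of $k$. Fix a $\Gamma$-invariant $\mathcal O$-lattice $L\subset\mathfrak h$. Its stabiliser $\Gamma_L$ in $H_+$ is a lattice in $G$ containing $\Gamma$, and we write $V_L$ for its covolume. With $v$ running over the finite places, put
$$K_v=\{g\in\widetilde{\mathbf H}(k_v):\pi(g)L_v=L_v\},\qquad K=\prod_vK_v,\qquad\widetilde\Gamma_L=\widetilde{\mathbf H}(k)\cap K.$$
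By strong approximation [PlR, Theorem 7.12], $\widetilde\Gamma_L$ is dense in $K$. Conjugation by $\gamma\in\Gamma_L$ lifts to an automorphism $g\mapsto\gamma(g)$ of $\widetilde{\mathbf H}$, which preserves each $K_v$ and $\widetilde\Gamma_L$. Thus $\pi(\widetilde\Gamma_L)$ is a normal subgroup of finite index in $\Gamma_L$.

At a finite place, $\varpi$ is a uniformiser, $q$ is the size of the residue field, $p$ is its characteristic, and $|\varpi|_v=q^{-1}$.

## 3. A quantitative Borel density theorem

Fix a simple factor $G_1$ of $G$. Let $H$ be $G_1$ if $G_1$ is a complex group, and its adjoint complexification otherwise. Let $\rho:G\to H$ be the natural map. Then $G$ acts irreducibly on the complex vector space $\mathfrak h_{\mathbb C}=\operatorname{Lie}H$, which has dimension $n$.

Fix $o\in X$ and put $B_t=\{g\in G:\operatorname{dist}(o,go)\le t\}$. For a discrete subgroup $\Lambda\subset G$, let $H_t(\Lambda)$ be the Zariski closure in $H$ of the group generated by $\rho(\Lambda\cap B_t)$.

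**Theorem 3.1.** *Let $\Lambda$ be a random discrete subgroup of $G$ whose law is invariant under conjugation. For $0\le r\le R$,*
$$\mathbb P\big(H_r(\Lambda)\ne1\ \text{ and }\ H_R(\Lambda)\ne H\big)\le Ce^{-c(R-r)}.$$

To deduce (I), take $\Lambda=g^{-1}\Gamma g$ with $\Gamma g$ uniformly distributed in $\Gamma\backslash G$. Then $\Lambda\cap B_t=g^{-1}\Gamma(go,t)g$. Moreover $\rho|_\Gamma$ is the injection $\Gamma\subset\mathbf H(k)\subset\mathbf H(\mathbb C)=H$ given by an embedding $k\to\mathbb C$. So the event in the theorem is that the image of $go$ lies in $M_{\le r}\setminus W_R$.

The proof uses three lemmas. For a group $F$, let $F^{[e]}$ be the subgroup generated by $e$-th powers. Write $\operatorname{Fix}$ for the space of fixed vectors in $\mathfrak h_{\mathbb C}$.

**Lemma 3.2.** *There are bounded integers $e$ and $C_0$ such that every finite subgroup $F\subset H$ satisfies $\operatorname{Fix}(F^{[e]})\ne0$ and $[F:F^{[e]}]\le C_0$. If $F$ is irreducible on $\mathfrak h_{\mathbb C}$, then $|F|\le C_0$.*

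*Proof.* By Jordan's theorem, $F$ has an abelian subgroup $A$ of index at most $j=j(n)$. Diagonalise $A$, with characters $\chi_1,\dots,\chi_n$. Each element of $A$ lies in a maximal torus of $H$, and so fixes a nonzero vector. Hence $A=\bigcup_i\ker\chi_i$, and some $\ker\chi_i$ has index at most $n$ in $A$. This kernel contains $F^{[e]}$ for $e=(nj)!$, which gives the first claim.

As $A$ is generated by $n$ elements, $[F:F^{[e]}]\le je^n$. If $F$ is irreducible, the nonzero $F$-invariant space $\operatorname{Fix}(F^{[e]})$ is everything, so $F^{[e]}=1$. ∎

Let $\Omega$ be the compact space of nonzero proper linear subspaces of $\mathfrak h_{\mathbb C}$.

**Lemma 3.3.** *To each algebraic subgroup $1\ne F\subsetneq H$ one can attach a probability measure $\nu_F$ on $\Omega$ and an integer $\tau(F)\in[1,\tau_0]$, with $\tau_0$ bounded, so that:*

* *$\nu_{hFh^{-1}}=h_*\nu_F$ and $\tau(hFh^{-1})=\tau(F)$ for $h\in H$;*
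* *if $F\subset F'$, then $\tau(F)\le\tau(F')$, and equality implies $\nu_F=\nu_{F'}$.*

*Proof.* We distinguish three cases.

* If $F$ is finite and $F^{[e]}=1$, put $\tau(F)=|F|\le C_0$. Let $\nu_F$ be the average of the point masses at $\operatorname{Fix}(f)$ for $f\in F\setminus\{1\}$.
* If $F$ is finite and $F^{[e]}\ne1$, put $\tau(F)=C_0+\operatorname{codim}\operatorname{Fix}(F^{[e]})$. Let $\nu_F$ be the point mass at $\operatorname{Fix}(F^{[e]})$.
* If $\dim F>0$, put $\tau(F)=C_0+n+\dim F$. Let $\nu_F$ be the point mass at $\operatorname{Lie}F$.

Both properties are immediate from these definitions. ∎

**Lemma 3.4.** *Let $\nu,\nu'$ be finite measures on $\Omega$ with $g_*\nu\le\nu'$ for all $g\in B_s$. Then $\nu(\Omega)\le Ce^{-cs}\nu'(\Omega)$.*

*Proof.* There is no $G$-invariant probability measure on $\Omega$. Indeed, every orbit of a unipotent one-parameter subgroup converges to a fixed point. By Poincaré recurrence, an invariant measure is therefore carried by the fixed points of that subgroup. Finitely many such subgroups generate $G$, and $G$ fixes no point of $\Omega$.

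For $g\in G$ and $\kappa>0$, the probability measures $\mu$ with $\|g_*\mu-\mu\|\le2\kappa$ (total variation norm) form a weak-* closed set. The intersection of all these sets is empty. By compactness there are $\kappa>0$ and a finite set $\Phi\ni1$, say $\Phi\subset B_a$ with $a>0$, such that every $\mu$ satisfies $\|g_*\mu-\mu\|>2\kappa$ for some $g\in\Phi$.

It follows that for every finite measure $\mu$, the least upper bound $\bigvee_{g\in\Phi}g_*\mu$ has mass at least $(1+\kappa)\mu(\Omega)$. By induction, $\bigvee_{g\in\Phi^j}g_*\nu$ has mass at least $(1+\kappa)^j\nu(\Omega)$. For $j=\lfloor s/a\rfloor$ this measure is at most $\nu'$. ∎

*Proof of Theorem 3.1.* Put $s=(R-r)/4\tau_0$. On the event in question, the $\tau_0+1$ groups $H_{r+4js}(\Lambda)$, $0\le j\le\tau_0$, are nested, nontrivial and proper. So two consecutive ones have the same value of $\tau$. It therefore suffices to bound, for fixed $t$, the probability of the event
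$$A=\{\Lambda:\ H_t(\Lambda)\ne1,\ \ H_{t+4s}(\Lambda)\ne H,\ \ \tau(H_t(\Lambda))=\tau(H_{t+4s}(\Lambda))\}.$$
Set $\nu_F=0$ for $F=1$ and $F=H$, and define
$$\nu=\mathbb E\big[1_A\,\nu_{H_t(\Lambda)}\big],\qquad\nu'=\mathbb E\big[\nu_{H_{t+2s}(\Lambda)}\big].$$
For $g\in B_s$ we have
$$\rho(g)H_t(\Lambda)\rho(g)^{-1}\subset H_{t+2s}(g\Lambda g^{-1})\subset\rho(g)H_{t+4s}(\Lambda)\rho(g)^{-1}.$$
If $\Lambda\in A$, Lemma 3.3 then gives $\nu_{H_{t+2s}(g\Lambda g^{-1})}=g_*\nu_{H_t(\Lambda)}$. Taking expectations and using invariance, we get $g_*\nu\le\nu'$. Since $\nu'(\Omega)\le1$, Lemma 3.4 gives $\mathbb P(A)=\nu(\Omega)\le Ce^{-cs}$. ∎

## 4. Counting Zariski dense tuples

Sections 4–6 prove (II). Fix $R\ge0$ and put $Q=e^{R+d}$. Note that $C$, $C^d$ and $e^{CR}$ are all at most bounded powers of $Q$.

For $x\in X$ and $v\in S$, the Cartan involution at $x$ defines a Euclidean or Hermitian norm on $\mathfrak h\otimes k_v$. Let $\|\cdot\|_{x,v}$ be the associated operator norm. For $g\in G$,
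$$\|T\|_{gx,v}=\|g_v^{-1}Tg_v\|_{x,v},\qquad c\operatorname{dist}(x,gx)\le\max_{v\in S}\log\|g_v\|_{x,v}\le C\operatorname{dist}(x,gx).\tag{4.1}$$
At the other archimedean places the Killing form is definite, and the elements of $\mathbf H(k)$ are isometries for it.

Call $a\in\mathcal O$ **small** if its conjugates have modulus at most $Ce^{CR}$ at the places in $S$, and at most $C$ at the other archimedean places. Whatever bounded constant is used here, two facts hold.

* A nonzero small $a$ has $1\le|\mathrm N_{k/\mathbb Q}\,a|\le Q^C$. Hence all its conjugates have modulus at least $Q^{-C}$.
* There are at most $Q^C$ small integers. To see this, cut each of the $d$ discs into cells of diameter less than $1$. Two integers that lie in the same cell under every embedding are equal.

Put $m=N+C_0$. A **frame** is a tuple $\boldsymbol\gamma=(\gamma_1,\dots,\gamma_m)$ in $\Gamma_L$ that generates a Zariski dense subgroup of $\mathbf H$, and whose first $N$ entries form a basis of $E$. Put
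$$X(\boldsymbol\gamma)=\{x\in X:\operatorname{dist}(x,\gamma_ix)\le NR\text{ for all }i\}.$$
Call the frame **short** if $X(\boldsymbol\gamma)\ne\emptyset$.

**Lemma 4.1.** *If $\Gamma(x,R)$ generates a Zariski dense subgroup of $\mathbf H$, then $x\in X(\boldsymbol\gamma)$ for some frame $\boldsymbol\gamma$ with entries in $\Gamma$.*

*Proof.* The linear spans of the sets $\Gamma(x,R)^j$ increase strictly until they form an algebra. This algebra is $E$ by Burnside's theorem. So $\Gamma(x,NR)$ contains a basis of $E$.

As long as the group generated by the chosen elements is finite, add an element of $\Gamma(x,R)$ outside it. By Lemma 3.2 the group is infinite after at most $C_0$ steps. The Lie algebra of its Zariski closure is then a nonzero $E$-invariant subspace of $\mathfrak h$, so the group is dense. Pad the tuple with identity elements. ∎

Let $\boldsymbol\gamma$ be a short frame. The traces of words of bounded length in the $\gamma_i$ are small integers. Hence so are the nonzero Gram determinant
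$$\delta=\det\big(\operatorname{tr}\gamma_i\gamma_j\big)_{i,j\le N}$$
and its cofactors. If $(\gamma_i^*)$ is the dual basis for the trace form, each $\delta\gamma_i^*$ is therefore a combination of the $\gamma_j$ with small coefficients. Every endomorphism $T$ satisfies
$$T=\sum_{i\le N}\operatorname{tr}(T\gamma_i^*)\,\gamma_i.\tag{4.2}$$
In particular,
$$\delta\operatorname{End}_{\mathcal O}(L)\subset\sum_{i\le N}\mathcal O\gamma_i.\tag{4.3}$$

**Proposition 4.2.** *Every short frame has $\operatorname{vol}X(\boldsymbol\gamma)\le Q^C$. The short frames form at most $Q^C$ classes under conjugation by $\Gamma_L$.*

*Proof.* Suppose $x$ and $gx$ lie in $X(\boldsymbol\gamma)$, and let $v\in S$. We have $\|\gamma_i^*\|_{x,v}\le Q^C$ and $\|\gamma_i\|_{gx,v}\le Q^C$. By (4.2),
$$\|g_v^{-1}Tg_v\|_{x,v}=\|T\|_{gx,v}\le Q^C\|T\|_{x,v}\qquad(T\in E\otimes k_v).$$
Taking $T$ of rank one gives $\|g_v\|_{x,v}\|g_v^{-1}\|_{x,v}\le Q^C$. Both factors are at least $1$, because $\det g_v=1$. By (4.1), $X(\boldsymbol\gamma)$ has diameter at most $C\log Q$, so its volume is at most $Q^C$.

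The list of all traces $\operatorname{tr}(\gamma_i\gamma_j)$ and $\operatorname{tr}(\gamma_i\gamma_j\gamma_l)$, for $i,j,l\le m$, takes at most $Q^C$ values. It determines the coordinates of all $\gamma_i$ and $\gamma_i\gamma_j$ in the basis $\gamma_1,\dots,\gamma_N$. So two frames with the same list differ by an automorphism of the $k$-algebra $E$. By Zariski density this automorphism preserves $\mathbf H$. The induced automorphism of $\mathbf H$ is conjugation by its differential, which lies in $\operatorname{Aut}(\mathfrak h)(k)$. Hence the short frames form at most $Q^C$ classes under $H_+$.

Finally, fix a short frame $\boldsymbol\gamma$, and consider the $a\in H_+$ for which $a^{-1}\boldsymbol\gamma a$ has entries in $\Gamma_L$. The $\Gamma_L$-class of $a^{-1}\boldsymbol\gamma a$ is determined by the lattice $L'=aL$, which is stable under $\boldsymbol\gamma$. At a finite place, let $j$ be maximal with $L'_v\subset\varpi^jL_v$. Then $\operatorname{End}(L_v)L'_v=\varpi^jL_v$, so (4.3) gives
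$$\delta\varpi^jL_v\subset L'_v\subset\varpi^jL_v.$$
Since $\det a=1$, we have $j\le0\le j+\operatorname{ord}_v\delta$. Thus $\delta L\subset L'\subset\delta^{-1}L$. Every submodule of $\delta^{-1}L/\delta L$ is generated by $n$ elements, so there are at most $|\mathrm N\delta|^{2n^2}\le Q^C$ choices for $L'$. ∎

By Lemma 4.1, $W_R$ is covered by the images of the sets $X(\boldsymbol\gamma)$, one for each $\Gamma$-class of short frames in $\Gamma$. The $\Gamma$-classes inside the $\Gamma_L$-class of $\boldsymbol\gamma$ are represented by the tuples $a^{-1}\boldsymbol\gamma a$, where $a\Gamma\in\Gamma_L/\Gamma$ is fixed by every $\gamma_i$. Denote common fixed points by a superscript. Then
$$\operatorname{vol}(W_R)\le Q^C\max_{\boldsymbol\gamma\text{ short}}\big|(\Gamma_L/\Gamma)^{\boldsymbol\gamma}\big|.\tag{4.4}$$

## 5. Fixed points on congruence quotients

Put $\sigma=1/(4n)$. The goal of this section is the following bound, in which $U$ need not be a product of local subgroups.

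**Proposition 5.1.** *Let $\boldsymbol\gamma$ be a short frame, and let $U\subset K$ be an open subgroup stable under the automorphisms $\gamma_i$. Then $|(K/U)^{\boldsymbol\gamma}|\le Q^C[K:U]^{1-\sigma}$.*

### Good and bad places

The elements $\gamma_i-1$, $i\le N$, span a subspace of $E$ of codimension at most one. The determinant is an irreducible polynomial of degree $n>1$, so it does not vanish identically on this subspace. Hence there are $e_i\in\{0,\dots,n\}$ such that
$$\theta=\sum_{i\le N}e_i(\gamma_i-1)$$
is invertible. Let $p_0$ be a large integer depending only on $G$, to be fixed below, and put
$$D=p_0!\cdot\delta\cdot\det\theta.$$
This is a nonzero small integer, so $|\mathrm ND|\le Q^C$. Call a finite place **bad** if it divides $D$, and **good** otherwise.

**Lemma 5.2.** *Let $v$ be good. Then $\mathbf H_{k_v}$ extends to an adjoint semisimple group scheme $\mathcal H$ over $\mathcal O_v$ whose Lie algebra is a scalar multiple of $L_v$ and has unimodular Killing form. Its simply connected cover $\widetilde{\mathcal H}\to\mathcal H$ is finite étale. Moreover $\Gamma_L\subset\mathcal H(\mathcal O_v)$ and $K_v=\widetilde{\mathcal H}(\mathcal O_v)$.*

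*Proof.* By (4.3) the $\gamma_i$ span $\operatorname{End}(L_v)$. The lattice $[L_v,L_v]$ is stable under them, so it equals $\lambda L_v$ for a scalar $\lambda$. Then $\mathcal L=\lambda^{-1}L_v$ satisfies $[\mathcal L,\mathcal L]=\mathcal L$. Thus $\mathcal L/\varpi\mathcal L$ is a perfect Lie algebra of dimension $n$.

By Cartan's criterion, such an algebra has nonzero Killing form in characteristic zero. For fixed $n$ this is a first-order statement about the field, so it also holds in all characteristics $p>p_0$ once $p_0$ is large. The radical of the Killing form of $\mathcal L/\varpi\mathcal L$ is therefore a proper subspace. It is stable under the $\gamma_i$, so it is zero.

A Lie algebra with unimodular Killing form over a commutative ring is the Lie algebra of an adjoint semisimple group scheme [Va]. This gives $\mathcal H$, whose generic fibre is $\operatorname{Aut}(\mathfrak h\otimes k_v)^\circ=\mathbf H_{k_v}$. The cover is étale once $p_0\ge|\mathbf Z|$. The groups $\mathcal H(\mathcal O_v)$ and $\widetilde{\mathcal H}(\mathcal O_v)$ are hyperspecial, hence maximal compact [T, §3.8]. They preserve $L_v$, so they are its full stabilisers. ∎

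### A word map

Define $w:\widetilde{\mathbf H}\to\widetilde{\mathbf H}$ by
$$w(g)=\prod_{i\le N}\big(g^{-1}\gamma_i(g)\big)^{e_i}.$$
Identify all tangent spaces with $\mathfrak h$ by left translation. By the product rule, the differential of $w$ at $g$ is a signed sum of boundedly many words of bounded length in $\pi(g)^{\pm1}$ and the $\gamma_i^{\pm1}$. At $g=1$ it equals $\theta$.

Let $J(g)$ be its determinant. In a basis of $L_v$, the function $J$ is a polynomial of bounded degree in the entries of $\pi(g)$, with coefficients in $\mathcal O_v$. Also $J(1)=\det\theta$.

**Lemma 5.3.** *Let $U\subset P\subset K_v$ be open $\boldsymbol\gamma$-stable subgroups, and let $\mu$ be the Haar probability measure on $P$. For every $t>0$,*
$$|(P/U)^{\boldsymbol\gamma}|\le C/t+[P:U]\cdot\mu\{g\in P:|J(g)|_v<t\}.$$

*Proof.* Each fibre of $w$ has at most $C$ points with $J\ne0$. Indeed, their images under $\pi$ are isolated solutions of a system of equations of bounded degree in $n^2$ variables: the equations of $\operatorname{Aut}(\mathfrak h)\cap\mathrm{SL}(\mathfrak h)$, together with the word equation. So Bézout's theorem applies.

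Let $F\subset P$ be the union of the fixed cosets. If $g\in F$, then every $g^{-1}\gamma_i(g)$ lies in $U$, so $w(F)\subset U$. The change of variables formula gives $\int_F|J|_v\,d\mu\le C\mu(U)$. Hence $\mu(F)\le C\mu(U)/t+\mu\{|J|_v<t\}$. Divide by $\mu(U)$. ∎

### Proof of Proposition 5.1

For a profinite group $P$ on which the $\gamma_i$ act by automorphisms, put
$$a(P)=\sup_U\frac{|(P/U)^{\boldsymbol\gamma}|}{[P:U]^{1-\sigma}},$$
where $U$ runs over the stable open subgroups. Clearly $a(P)\le|P|$ if $P$ is finite. If $P'$ is a stable closed normal subgroup, then
$$a(P)\le a(P')\,a(P/P').\tag{5.1}$$
Indeed, fixed points of $P/U$ map to fixed points of $P/P'U$. The fibre through a fixed point $gU$ is equivariantly isomorphic to $P'/(P'\cap gUg^{-1})$, which has size $[P'U:U]$.

An open subgroup of $K$ contains the product of all but finitely many $K_v$. So (5.1) gives $a(K)\le\prod_va(K_v)$, and we estimate each factor.

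*Bad places.* Let $P$ be the kernel of the action of $K_v$ on $L_v/D^2L_v$. Then $[K_v:P]\le|D|_v^{-2n^2}$. On $P$ we have $J\equiv\det\theta\pmod{D^2}$, so $|J|_v=|\det\theta|_v\ge|D|_v$. Lemma 5.3 gives $a(P)\le C|D|_v^{-1}$. Since $|D|_v^{-1}\ge2$, it follows from (5.1) that $a(K_v)\le|D|_v^{-C}$.

*Good places.* We show that $a(K_v)=1$. The constants in this step do not depend on $p_0$. Let $P$ be the kernel of the surjection $K_v\to\widetilde{\mathcal H}(\mathbb F_q)$. It is a stable pro-$p$ group on which $|J|_v=1$. Lemma 5.3 bounds the number of fixed points on any $P/U$ by $C$, while a proper open subgroup has index at least $p>p_0$. So $a(P)=1$ if $p_0$ is large.

Next we claim that $J$ vanishes on a proportion at most $C/q$ of $\widetilde{\mathcal H}(\mathbb F_q)$. All derivations of $\mathcal L/\varpi\mathcal L$ are inner, because its Killing form is nondegenerate. So the special fibre of $\mathcal H$ is an irreducible component of $\operatorname{Aut}(\mathcal L/\varpi\mathcal L)\cap\mathrm{SL}_n$, and it has bounded degree. The polynomial $J$ is nonzero at the identity. Its zero locus in the special fibre thus has dimension at most $n-1$ and bounded degree, and so has at most $Cq^{n-1}$ rational points. The claim follows, since $\pi$ has bounded degree and
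$$(q-1)^n\le|\widetilde{\mathcal H}(\mathbb F_q)|\le(q+1)^n.$$

Now let $P\subset U\subsetneq K_v$ be a stable subgroup of index $I$. As $\widetilde{\mathcal H}$ is simply connected, $\widetilde{\mathcal H}(\mathbb F_q)$ is generated by elements of $p$-power order [St, Theorem 12.4]. It therefore acts trivially on every set with fewer than $p$ elements. Hence $p\le I\le q^{2n}$. Lemma 5.3 with $t=1$ gives
$$|(K_v/U)^{\boldsymbol\gamma}|\le C+CI/q\le2CI^{1-2\sigma}\le I^{1-\sigma},$$
provided $p_0^\sigma\ge2C$. We now fix $p_0$. Then $a(K_v/P)=1$, and so $a(K_v)=1$.

Altogether $a(K)\le\prod_{v\mid D}|D|_v^{-C}=|\mathrm ND|^C\le Q^C$. ∎

### Consequence for congruence lattices

Let $\Gamma$ be a congruence lattice. Put $\widetilde\Gamma=\{g\in\widetilde\Gamma_L:\pi(g)\in\Gamma\}$, and let $U$ be its closure in $K$. This is an open $\Gamma$-stable subgroup. The congruence hypothesis and strong approximation give $\widetilde\Gamma_L/\widetilde\Gamma=K/U$. Put
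$$I=[K:U]=[\pi(\widetilde\Gamma_L)\Gamma:\Gamma].$$

The normal subgroup $\pi(\widetilde\Gamma_L)$ has $[\Gamma_L:\Gamma]/I$ orbits on $\Gamma_L/\Gamma$. Suppose an orbit contains a point $a\Gamma$ fixed by a short frame $\boldsymbol\gamma$. Translating by $a^{-1}$ and replacing $\boldsymbol\gamma$ by $a^{-1}\boldsymbol\gamma a$, we may assume that $a=1$ and that $\boldsymbol\gamma$ lies in $\Gamma$. Then $\gamma_i\pi(g)\Gamma=\pi(\gamma_i(g))\Gamma$, so the orbit is equivariantly isomorphic to $K/U$. By Proposition 5.1 it contains at most $Q^CI^{1-\sigma}$ fixed points. Now (4.4) and $[\Gamma_L:\Gamma]=V/V_L$ give
$$\operatorname{vol}(W_R)\le Q^C\,\frac{V}{V_L\,I^{\sigma}}.\tag{5.2}$$

## 6. Proof of (II)

It remains to control $h=[\Gamma_L:\pi(\widetilde\Gamma_L)]$. We follow the method of Borel and Prasad [BP], which simplifies because we may lose powers of $Q$.

**Lemma 6.1.** *If a short frame exists, then $h\le Q^CV_L^6$.*

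*Proof.* Let $\mathfrak D_k$ be the absolute value of the discriminant of $k$.

*Lower bound for the covolume.* Each $K_v$ lies in a parahoric subgroup $P_v$, with equality at the good places. Prasad's formula [P, Theorem 3.7 and Proposition 2.10] computes the covolume of $\widetilde{\mathbf H}(k)\cap\prod P_v$ in $\widetilde{\mathbf H}(k\otimes\mathbb R)$. The Haar measure used depends only on this Lie group and gives mass one to the compact factors. The covolume equals $c_0^d\,\mathfrak D_k^{n/2}$, with $c_0>0$ depending only on the Dynkin type, times factors that are all at least $1$. These factors are a power of a relative discriminant, the Tamagawa number, and local terms. The map $\prod_{v\in S}\widetilde{\mathbf H}(k_v)\to G$ has bounded degree, so
$$hV_L\ge C^{-d}\,\mathfrak D_k^{n/2}.\tag{6.1}$$

*Upper bound for the index.* Let $T$ be the set of bad places, so that $2^{|T|}\le|\mathrm ND|\le Q^C$. Let $k_T$ be the maximal extension of $k$ unramified at all good places. By Lemma 5.2, all preimages under $\pi$ of elements of $\Gamma_L$ are defined over $k_T$. So the coboundary map embeds $\Gamma_L/\pi(\widetilde\Gamma_L)$ in $H^1(\operatorname{Gal}(k_T/k),Z)$, where $Z=\mathbf Z(\bar k)$.

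Let $k'\subset k_T$ be the field of definition of the points of $Z$. Its degree $f$ over $k$ is at most $|\operatorname{Aut}Z|$. Inflation and restriction give
$$h\le C\,|\operatorname{Hom}(\operatorname{Gal}(k_T/k'),Z)|.$$

Put $e=|Z|$. By class field theory, a character of $\operatorname{Gal}(k_T/k')$ of order dividing $e$ is an idele class character of $k'$. Up to a character of the class group, it is determined by its restrictions to the archimedean components and to the unit groups $\mathcal O_u^\times$ at places $u$ above $T$. Since $|\mathcal O_u^\times/\mathcal O_u^{\times e}|\le e/|e|_u$, there are at most $C^{d+|T|}\,|\mathrm{Cl}(k')|$ such characters.

Every ideal class contains an integral ideal of norm at most $\mathfrak D_{k'}^{1/2}$, so
$$|\mathrm{Cl}(k')|\le\zeta_{k'}(2)\,\mathfrak D_{k'}\le2^{fd}\,\mathfrak D_{k'}.$$
At a place $u$ with ramification index $e_u$, the different of $k'/k$ has exponent at most $e_u-1+\operatorname{ord}_u(e_u)$. Hence the different divides $f!\,D$, and $\mathfrak D_{k'}\le Q^C\mathfrak D_k^f$. If $Z$ is a product of $z$ cyclic groups, we conclude that $h\le Q^C\mathfrak D_k^{zf}$.

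In every case $zf\le3n/7$:

* in type $A_j$ we have $zf\le j$ and $n=j(j+2)$;
* in type $D_{2j}$ with $j\ge2$ we have $zf\le12$ and $n\ge28$;
* in all other types $zf\le2$ and $n\ge10$.

Together with (6.1) this gives $h\le Q^C(hV_L)^{6/7}$, which is the claim. ∎

If no short frame exists, then $W_R$ is empty. Otherwise Lemma 6.1 gives
$$V\le V_L\,h\,I\le Q^CV_L^7\,I,$$
and also $V_L\ge Q^{-C}$, because $h\ge1$. Since $7\sigma<1$, it follows that $V^\sigma\le Q^CV_LI^\sigma$. Substituting in (5.2) gives $\operatorname{vol}(W_R)\le Q^CV^{1-\sigma}$, which is (II). ∎

## 7. Proof of Theorem A

We first recall the proof of (III) from [FHR1]. For a finite set $F\subset\mathrm{GL}_n(k)$, let $R_v(F)$ be its joint spectral radius at $v$, for the absolute value extending the usual one on $\mathbb Q_v$. Breuillard's height gap theorem [Br] states that
$$\frac1d\sum_v[k_v:\mathbb Q_v]\log^+R_v(F)>\varepsilon_0(n)>0$$
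unless $F$ generates a virtually solvable group. For $F=\Gamma(x,R)$ we have $R_v(F)\le1$ outside $S$, and $R_v(F)\le e^{CR}$ on $S$. So the left side is at most $CR/d$. This proves (III), with some $\varepsilon\in(0,1]$.

Let $C_1$ be the constant in (II). Put
$$\eta=\frac{\sigma}{2C_1+1},\qquad R=\varepsilon\max(d,\eta\log V).$$
If $d\ge\eta\log V$, then $W_R$ is empty by (III). Otherwise $R+d\le2\eta\log V$, and (II) gives $\operatorname{vol}(W_R)\le V^{1-\eta}$. In both cases $\operatorname{vol}(W_R)\le e^{-R}V$.

We may assume $c\le1$ in (I). For $r\le R$ we then obtain
$$\operatorname{vol}(M_{\le r})\le Ce^{\,r-cR}V,$$
and for $r>R$ this bound is trivial. Since $R\ge\frac\varepsilon2(d+\eta\log V)$, the inequality of Theorem A holds with $\alpha=c\varepsilon\eta/2$.

To obtain the Conjecture exactly as stated, take $\beta\le\alpha/2$. Then $\operatorname{vol}(M_{\le\beta\log V})\le V^{1-\alpha/4}$ whenever $V$ exceeds some $V_0$, and this is trivial when $V\le1$. Only finitely many irreducible arithmetic quotients have $1<V\le V_0$ [BP]. For each of them $\operatorname{vol}(M_{\le r})\to0$ as $r\to0$, so the inequality holds for them too after decreasing $\beta$. ∎

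## 8. Proofs of the corollaries

### Corollary B

We use the method of DeGeorge–Wallach [DW] and Sarnak–Xue [SX]. The input is the estimate
$$\int_M\big(|\Gamma(x,r)|-1\big)\,dx\le Ce^{Cr}V^{1-\alpha}.\tag{8.1}$$

To prove it, let $1\ne\gamma\in\Gamma$. As $\Gamma$ is cocompact, $\gamma$ is semisimple, so it has an eigenvalue $\lambda\ne1$ on $\mathfrak h$. This is an algebraic integer of degree at most $nd$.

If $\lambda$ is a root of unity, its order is at most $Cd^2$, so all its conjugates are at distance at least $cd^{-2}$ from $1$. Otherwise its Mahler measure is at least $1+c/d$, by Dobrowolski's bound [Do]. Its conjugates off the unit circle are eigenvalues of $\gamma$ at places in $S$, so there are boundedly many of them, and one has modulus at least $1+c/d$.

In both cases every $G$-conjugate of $\gamma$ avoids the ball of radius $cd^{-2}$ about $1\in G$. Packing gives $|\Gamma(x,r)|\le Cd^Ce^{Cr}$. The integrand in (8.1) is supported on $M_{\le r}$, and the factor $e^{-\alpha d}$ in Theorem A absorbs $d^C$. This proves (8.1).

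*Part 3.* Since $\xi$ is not tempered, there is $f\in C_c(G)$ with $\|\xi(f)\|=1$ whose norm in the regular representation is some $\kappa<1$. The function $\varphi=(f^**f)^{*t}$ is positive definite and supported in $B_{C_\xi t}$. It satisfies $\|\varphi\|_\infty=\varphi(1)\le\kappa^{2t-2}\|f\|_2^2$. The multiplicity of $\xi$ is at most the trace of $\varphi$ on $L^2(\Gamma\backslash G)$. By (8.1) this trace is
$$\int_{\Gamma\backslash G}\sum_{\gamma\in\Gamma}\varphi(g^{-1}\gamma g)\,dg\le C_\xi\kappa^{2t}\big(V+e^{C_\xi t}V^{1-\alpha}\big).$$
Take $t=\lceil c_\xi\log V\rceil$ with $c_\xi$ small.

*Parts 1 and 2.* Let $\nu_i$ be the spectral measure, per unit volume, of the Laplacian $\Delta_i$ on $i$-forms on $X$. We use the following consequences of the Plancherel formula (see [O]):

* $\nu_i$ has polynomial growth, and $\nu_i(\{0\})=\beta_i^{(2)}(X)$;
* $0\notin\operatorname{supp}\nu_i$ if $|2i-\dim X|>\ell$;
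* $\nu_i([0,\lambda])\le C\lambda^{\ell/2}$ for $0<\lambda\le1$, because each tempered series has at least $\ell$ continuous parameters.

Fix an even Schwartz function $\psi$ whose Fourier transform is supported in $[-1,1]$, with $\psi(0)=1$ and $0\le\psi<1$ away from $0$. For an integer $t\ge1$, let $F(\lambda)$ be either $\psi(\sqrt\lambda)^t$ or $\psi(t\sqrt\lambda)$. By finite propagation speed, the kernel of $F(\Delta_i)$ on $X$ is supported within distance $t$ of the diagonal. It is positive semidefinite, so it is bounded by $\nu_i(F)=\int F\,d\nu_i$. For $t=\lceil c\log V\rceil$ with $c$ small, (8.1) gives
$$b_i(M)\le\operatorname{tr}F(\Delta_i^M)=V\nu_i(F)\big(1+O(V^{-\alpha/2})\big).\tag{8.2}$$

The second choice of $F$ has $\nu_i(F)\le Ct^{-\ell}$, which proves Part 2. The first choice has $\nu_i(F)\le Ce^{-ct}$ when $|2i-\dim X|>\ell$, which proves Part 1 in those degrees.

If $\ell=0$, only the middle degree remains. The nonzero spectrum cancels in alternating sums, both on $M$ and on $X$, so
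$$\sum_i(-1)^i\operatorname{tr}F(\Delta_i^M)=\sum_i(-1)^ib_i(M),\qquad\sum_i(-1)^i\nu_i(F)=\sum_i(-1)^i\beta_i^{(2)}(X).$$
The estimate in the middle degree now follows from (8.2) and the estimates in the other degrees. ∎

### Corollary C

Let $s$ be the total number of cusps and cone points of $M$. By Gauss–Bonnet, the genus differs from $V/4\pi$ by at most $1+s/2$. The proof of [FR, Proposition 4.1] shows that $s\le C\operatorname{vol}(M_{\le r_0})$, where $r_0$ is a Margulis constant. Now apply Theorem A, recalling that $V\ge\pi/21$. ∎

### Corollary D

Let $\Gamma$ be any irreducible arithmetic lattice for which the congruence kernel of $\widetilde{\mathbf H}$ has finite order $\kappa$. Define $\widetilde\Gamma$ and its closure $U$ as in Section 5. Then $\Gamma'=\Gamma\cdot\pi(U\cap\widetilde\Gamma_L)$ is a congruence lattice containing $\Gamma$ with index at most $\kappa$. The proportion of volume in the thin part does not increase in a cover. So Theorem A, applied to $\Gamma'$, gives
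$$\operatorname{vol}(M_{\le r})\le C\kappa^\alpha e^rV^{1-\alpha}.$$

A non-uniform irreducible lattice in higher rank is arithmetic by Margulis's theorem, and its group $\mathbf H$ is $k$-isotropic. Hence $S$ contains all archimedean places, and $d$ is bounded. By the solution of the congruence subgroup problem for isotropic groups of higher rank (see [PR]), $\kappa$ is at most the number of roots of unity in $k$. So $\kappa$ is bounded. ∎
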